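\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,longtable}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\e}{\varepsilon}
\newcommand{\rb}{\mathrm b}
\newcommand{\rw}{\mathrm w}
\newcommand{\dG}{d_\Gamma}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Boundary-layer analysis of a planar Coulomb gas at a hard wall, and hole probabilities at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a two-dimensional Coulomb gas of $n$ particles confined by an external potential and a hard wall. If the wall obstructs the gas, then a positive fraction of the particles condenses on it. The equilibrium measure is then singular, and the known next-order expansions of the free energy do not apply. We expand the free energy up to $o(n)$ at every temperature and for $C^2$ walls of any shape. The term of order $n$ consists of a bulk part and a boundary-layer part. As a consequence, we find the terms of order $n\log n$ and $n$ in the logarithm of the probability that a smooth region of the droplet contains no particle. For the Ginibre ensemble all constants are explicit.
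\end{abstract}

keywords: Coulomb gas; hard wall; boundary layers; hole probability; free energy.

\textbf{MSC}: 82B21, 60B20, 60F10, 31A15.

\section{Introduction}

The equilibrium measure describes a large system of repelling particles only to leading order. Two bodies of work go beyond it. One expands the free energy of Coulomb gases to the order at which the microscopic arrangement of the particles matters \cite{AS21,BBNY19,LS17,SS15}. The other resolves the layer that forms where particles on a line are pressed against an obstacle \cite{GMPS16,vM21}. In this paper we use the method of van Meurs \cite{vM21} to solve a problem that belongs to both: the next-order asymptotics of the probability that a planar Coulomb gas leaves a given region empty.

\paragraph{The gap in the theory of hole probabilities}
Let $\Omega\subset\R^2$ be a closed set, and call $\Gamma=\partial\Omega$ the wall. Given a potential $V$ and an inverse temperature $\beta>0$, set $g(x)=-\log|x|$ and
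\[
 E_n(\bx):=\sum_{i<j}g(x_i-x_j)+n\sum_{i=1}^nV(x_i),\qquad
 Z_n:=\frac1{n!}\int_{\Omega^n}e^{-\beta E_n(\bx)}\,d\bx .
\]
The Coulomb gas is the probability measure $\mathbb P_n$ on $\Omega^n$ with density proportional to $e^{-\beta E_n}$. The choice $\Omega=\R^2$, $\beta=2$, $V(x)=|x|^2/2$ gives the eigenvalues of the complex Ginibre ensemble. To leading order, $\log Z_n$ equals $-\beta n^2E(\mu_*)$, where the equilibrium measure $\mu_*$ minimizes
\[
 E(\mu):=\frac12\iint g(x-y)\,d\mu(y)d\mu(x)+\int V\,d\mu
\]
among the probability measures on $\Omega$. Throughout we write
\[
 \alpha:=1-\frac\beta4 .
\]
If there is no wall and $\mu_*$ has a sufficiently regular density $\rho$, then Lebl\'e and Serfaty \cite{LS17} proved that
\begin{equation}\label{LS}
 \log Z_n=-\beta n^2E(\mu_*)-\alpha n\log n-n\int\rho\,(f_\rb+\alpha\log\rho)+o(n)
\end{equation}
for a constant $f_\rb$ which depends only on $\beta$. The error was quantified in \cite{AS21,BBNY19}; see also \cite{Ser24}.

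The probability that an open set $U$ contains no particle is the quotient of the partition functions for $\Omega=\R^2\setminus U$ and for $\Omega=\R^2$. Formula \eqref{LS} applies to the denominator only. In the numerator, the mass expelled from $U$ sits on $\partial U$, and $\mu_*$ has no density. The leading term of the hole probability, of order $n^2$ in the exponent, goes back to \cite{GHS88,JLM93} for discs. For general holes it was determined by Adhikari and Reddy \cite{AR17}, Adhikari \cite{Adh18} and Charlier \cite{Cha23}; see also \cite{ASZ14}. Further terms are known for $\beta=2$ under rotational symmetry, where $Z_n$ is a product of one-dimensional integrals \cite{Cha24,For92}. Without symmetry, but still for $\beta=2$, there are precise results on the partition function for $V=0$ \cite{JV23} and on the local statistics at the wall \cite{CW25}. To our knowledge, the terms of order $n\log n$ and $n$ have not been established for general $\beta$, not even for a disc. This is the gap that we fill.

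\paragraph{The boundary-layer analysis of \cite{vM21}}
The subject of \cite{vM21} is a one-dimensional system at zero temperature which is pushed against a barrier. Following \cite{GMPS16}, the continuum minimizer is subtracted and the remainder is blown up at the barrier. The key step deals with the missing self-interactions. The singular kernel is written as a bounded positive definite kernel plus a nonnegative kernel of short range, as in \cite{KvM21}. For the first part the diagonal can be restored, which turns the energy into a square $\|T\nu\|_2^2$. This square controls the mass in the layer and the terms linear in $\nu$.

Our boundary layer is of a different kind. We assume that
\begin{equation}\label{mustar}
 \mu_*=\rho\,dx+\sigma\,ds,\qquad M:=\int_\Gamma\sigma\,ds,
\end{equation}
where $ds$ is arc length on $\Gamma$. About $Mn$ particles gather at the wall. Both their spacing and their distance to the wall should be of order $1/n$, whereas the spacing in the bulk is $n^{-1/2}$. After blowing up by the factor $n$, one therefore expects a two-dimensional gas in a half-plane, neutralized by a charged line. In physics this model describes counter-ions at a charged wall \cite{Jan84,ST11}. The layer also feels the effective potential $\zeta:=g*\mu_*+V-c_*$, where $c_*$ is such that $\zeta=0$ on $\supp\mu_*$. It does so through the slope
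\[
 \eta:=\max\{\partial_N\zeta,0\}\quad\text{on }\Gamma,
\]
where $N$ is the unit normal pointing into $\Omega$. We denote by $f_\rw(t)$ the free energy per particle of the half-plane model with unit line charge in the linear potential of slope $t\ge0$. It depends only on $\beta$ and $t$. We construct $f_\rb$ and $f_\rw$ in Section \ref{s:F}.

\paragraph{Expansion of the free energy}
Our main result is the following. The assumptions are stated in Section \ref{s:ass}. Roughly, they ask that $\Gamma$ and $V$ are $C^2$, that $\rho$ is bounded, that $\sigma$ is continuous and that $\zeta$ is $C^1$ up to the wall.

\begin{thm}\label{t}
Let $\beta>0$, and let $\Omega$ and $V$ satisfy Assumptions \ref{a:1} and \ref{a:2}. Then, as $n\to\infty$,
\[
 \log Z_n=-\beta n^2E(\mu_*)-\alpha(1+M)\,n\log n-nF+o(n),
\]
where
\begin{equation}\label{F}
 F:=\int_\Omega\rho\,\big(f_\rb+\alpha\log\rho\big)\,dx
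   +\int_\Gamma\sigma\,\Big(f_\rw\Big(\frac\eta\sigma\Big)+2\alpha\log\sigma\Big)\,ds .
\end{equation}
The integrands are read as $0$ where $\rho=0$ and $\sigma=0$, respectively. For $\beta=2$,
\begin{equation}\label{beta2}
 f_\rb=-\frac12\log(2\pi^2),\qquad f_\rw(t)=\int_0^1\log\Big(2x+\frac t\pi\Big)\,dx .
\end{equation}
\end{thm}

For holes in the droplet we verify the assumptions in Lemma \ref{l:hole}, and find that $\eta=0$. Subtracting the expansions for $\R^2\setminus U$ and $\R^2$ then gives:

\begin{cor}\label{c}
Let $\beta>0$ and $\Omega=\R^2$. Let $V$ satisfy Assumption \ref{a:1}, and suppose that $\mu_*$ has a bounded density $\rho$. Let $U$ be a bounded open set with $C^2$ boundary such that $\overline U\subset\supp\mu_*$. Let $\psi$ solve $-\Delta\psi=2\pi\rho$ in $U$ with $\psi=0$ on $\partial U$, and set $\sigma:=|\nabla\psi|/2\pi$ on $\partial U$ and $M:=\int_U\rho$. Then
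\begin{multline*}
 \log\mathbb P_n(\text{no particle lies in }U)
 =-\frac\beta2n^2\int_U\psi\rho\;-\;\alpha M\,n\log n\\
 +n\bigg(\kappa M+\alpha\int_U\rho\log\rho-2\alpha\int_{\partial U}\sigma\log\sigma\,ds\bigg)+o(n).
\end{multline*}
The constant $\kappa:=f_\rb-f_\rw(0)$ depends only on $\beta$. For $\beta=2$ it equals $1-\frac32\log2-\log\pi$.
\end{cor}

We prove Theorem \ref{t} in Section \ref{s:pf} by matching a liminf and a limsup inequality. The proof starts from the decomposition of \cite{vM21}. For the Coulomb kernel it is realized by smearing the charges, a device due to Onsager \cite{Ons39} which is also used in \cite{RS16}. In \cite{vM21} the diagonal and the short-range part have to be negligible. Here they are as large as the term we want to compute, so we keep both. We also let the regularization length vary from $1/n$ at the wall to $n^{-1/2}$ in the bulk. Testing the square against the logarithm of this length produces the term $n\log n$, and shows that the scales in between do not contribute.

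For the limsup inequality we glue cells with Neumann boundary conditions, as in \cite{AS21}. The main difficulty is the reverse inequality. In \cite{AS21,LS17} it rests on a screening procedure, which rearranges particles and needs a bounded background density. We use Lemma \ref{l:loc} instead. It states that, on average over cells of random position, orientation and size, the square $\|T\nu\|_2^2$ almost dominates the sum of the Neumann energies. No particle has to be moved. Averaging over rigid motions and over sizes is a classical way to localize Coulomb energies \cite{CLY88,GS95,Gre89}. Our version produces the same Neumann cells as the limsup construction, and it also works at the wall.

\paragraph{Discussion}
At every temperature, Corollary \ref{c} makes the dependence on the shape of the hole explicit up to $o(n)$. At order $n$ the shape of $\partial U$ enters through the entropy of the swept charge $\sigma$, and this dependence disappears at $\beta=4$. For the Ginibre ensemble and a disc of radius $r$ we have $\sigma=r/2\pi$, and Corollary \ref{c} gives
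\[
 -\frac{r^4}4n^2-\frac{r^2}2n\log n+r^2\big(1-\log(r\sqrt{2\pi})\big)n+o(n).
\]
This agrees with \cite{For92}. It is an independent check, because we derive \eqref{beta2} from two other examples.

The results have limits. For $\beta\ne2$ the constants $f_\rb$ and $f_\rw$ are characterized but not evaluated. We do not treat corners. We do not reach the term of order $\sqrt n$, which is known in the symmetric case with $\beta=2$ \cite{Cha24,For92}. Finally, we verify Assumption \ref{a:2} for holes in the droplet, but for a general wall it remains a hypothesis.

\paragraph{Organization of the paper}
Section \ref{s:not} lists the notation, and Section \ref{s:ass} contains the assumptions. In Section \ref{s:Fn} we subtract the equilibrium measure and decompose the kernel. Section \ref{s:pre} provides a priori bounds, the definition of $f_\rb$ and $f_\rw$, and the localization lemma. In Section \ref{s:pf} we prove Theorem \ref{t}.

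\section{Notation}\label{s:not}

\begin{longtable}{lll}
$\dG$ & distance to $\Gamma$; $\dG=\infty$ if $\Gamma=\emptyset$ & \\
$\Phi$ & tubular coordinates around $\Gamma$ & Sec.\ \ref{s:ass}\\
$m_n$ & the measure $n\mu_*$ & \\
$F_n$, $K_n$ & next-order free energy and partition function & \eqref{Fn}\\
$[u]_D$, $\|\nu\|_D$ & Dirichlet seminorm and its dual norm & \eqref{norm}\\
$T$ & convolutional square root of $g$ & \eqref{T}\\
$J_D$, $\cE_D$ & energy of points in a background, and its regularization & Lem.\ \ref{l:J}\\
$\delta_x^r$ & uniform probability measure on the disc $B(x,r)$ & \\
$\square_L$, $\square_L^+$ & the square $(-L/2,L/2)^2$, and its part where $z_2\ge0$ & \\
$\bar m^\rb$, $\bar m^\rw$ & uniform probability measures on $\square_L$ and on its midline $z_2=0$ & \\
$K^\rb_L$, $K^\rw_L$ & partition functions of a bulk cell and a wall cell & \eqref{KL}\\
$\varphi_\rb$, $\varphi_\rw$ & the integrands in \eqref{F} & \eqref{phi}\\
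$R_\Lambda$ & local length scale & \eqref{R}
\end{longtable}

Generic constants $C$ depend only on $\beta$, $\Omega$ and $V$, unless stated otherwise. We always take $n$ large in terms of the auxiliary parameters $\theta,\Lambda,L$. The symbol $o(1)$ refers to $n\to\infty$ with these parameters fixed. It is uniform in the configurations and cells under consideration.

\section{The domain $\Omega$ and the potential $V$}\label{s:ass}

\begin{ass}\label{a:1}
$\Omega$ is the closure of a nonempty open set. Its boundary $\Gamma$ is a finite, possibly empty, union of disjoint $C^2$ Jordan curves, and $\Omega$ lies locally on one side of $\Gamma$. The potential $V$ is $C^2$ in a neighbourhood of $\Omega$. If $\Omega$ is unbounded, then $V(x)/\log|x|\to\infty$ as $|x|\to\infty$.
\end{ass}

We identify $s$ with the point of $\Gamma$ that has arc length parameter $s$, and set $\Phi(s,y):=s+yN(s)$. For small $|y|$ this is a $C^1$ diffeomorphism with $\dG(\Phi(s,y))=|y|$. Moreover, $D\Phi(s,y)$ differs from the orthogonal matrix $D\Phi(s_0,0)$ by $O(|y|+|s-s_0|)$.

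By Frostman's theorem \cite[Ch.\ I]{ST97}, $\mu_*$ exists, is unique and has compact support. Among compactly supported probability measures of finite energy, it is characterized by the existence of a constant $c_*$ such that
\begin{equation}\label{EL}
 \zeta\ge0\ \text{ on }\Omega,\qquad \zeta=0\ \text{ on }\supp\mu_*,
\end{equation}
up to sets of zero capacity. Under the next assumption $\zeta$ is continuous, and there is no exceptional set.

\begin{ass}\label{a:2}
$\mu_*$ has the form \eqref{mustar} with $\rho\in L^\infty(\Omega)$ and $\sigma\in C(\Gamma)$. The function $\zeta$ is $C^1$ on $\Omega$, up to and including $\Gamma$.
\end{ass}

We need two facts about $\zeta$ near $S:=\supp(\rho\,dx)$. First,
\begin{equation}\label{z1}
 \nabla\zeta=0\quad\text{on }S,
\end{equation}
because $S\setminus\Gamma$ is dense in $S$ and consists of interior minima. Second,
\begin{equation}\label{z2}
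 \zeta(x)\le C|x-z|^2\qquad\text{if }z\in S\text{ and }2|x-z|\le\min\{1,\dG(z)\}.
\end{equation}
Indeed, on $B(z,2|x-z|)$ the function $\zeta$ is nonnegative and $\Delta\zeta=\Delta V-2\pi\rho$ is bounded. Since $\zeta(z)=0$, Harnack's inequality gives \eqref{z2}.

\begin{lem}\label{l:hole}
In the setting of Corollary \ref{c}, Assumption \ref{a:2} holds for $\R^2$ and for $\R^2\setminus U$. The equilibrium measure of $\R^2\setminus U$ is $\mu:=\rho1_{\R^2\setminus U}\,dx+\sigma\,ds$. It satisfies $\eta=0$, $\int\sigma\,ds=\int_U\rho$ and $E(\mu)-E(\mu_*)=\frac12\int_U\psi\rho$.
\end{lem}

\begin{proof}
Let $\zeta$ be the effective potential for $\R^2$. It is $C^1$ because $\rho$ is bounded. By elliptic regularity \cite[Thm.\ 9.15]{GT01}, $\psi\in W^{2,p}(U)$ for all $p<\infty$. Hence $\psi\in C^1(\overline U)$ and $\sigma$ is continuous. Extend $\psi\ge0$ by $0$. Then $-\Delta\psi=2\pi(\mu_*-\mu)$ on $\R^2$. Thus $\mu$ has mass $1$ and $g*\mu=g*\mu_*-\psi$. Consequently $g*\mu+V-c_*=\zeta$ outside $U$, and $\mu$ satisfies \eqref{EL}. Since $\zeta$ is minimal on $\overline U$, we have $\eta=0$. Finally, $E(\mu)-E(\mu_*)=\frac12\int\psi\,d(\mu_*-\mu)+\int\zeta\,d(\mu-\mu_*)=\frac12\int_U\psi\rho$.
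\end{proof}

\section{Explicit expression of the next-order energy}\label{s:Fn}

A \emph{background} is a compactly supported measure $m\ge0$ which is the sum of a bounded density and of bounded line densities on finitely many $C^1$ arcs. For distinct points $\bx=(x_1,\dots,x_k)$ and a background of mass $k$, let
\[
 J(\bx,m):=\frac12\iint_{x\ne y}g(x-y)\,d\nu_0(y)d\nu_0(x),\qquad\nu_0:=\sum_i\delta_{x_i}-m .
\]
Expanding $E_n$ around $m_n=n\mu_*$ and using \eqref{EL} gives the splitting formula of \cite{SS15},
\[
 E_n(\bx)=n^2E(\mu_*)+J(\bx,m_n)+n\sum_i\zeta(x_i).
\]
The expansion in Theorem \ref{t} is therefore equivalent to $F_n\to F$, where
\begin{equation}\label{Fn}
 F_n:=-\frac{\log K_n}n-\alpha(1+M)\log n,\qquad
 K_n:=\frac1{n!}\int_{\Omega^n}e^{-\beta J(\bx,m_n)-\beta n\sum_i\zeta(x_i)}\,d\bx .
\end{equation}

Let $D$ be $\R^2$ or an open square. For a signed measure $\nu$ of mass zero with compact support in $\overline D$, set
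\begin{equation}\label{norm}
 \|\nu\|_D:=\sup\Big\{\int u\,d\nu:\ u\text{ Lipschitz},\ [u]_D\le1\Big\},\qquad
 [u]_D^2:=\frac1{2\pi}\int_D|\nabla u|^2 .
\end{equation}
We drop the subscript if $D=\R^2$. If $\nu$ is a difference of backgrounds, then
\begin{equation}\label{T}
 \|\nu\|^2=\iint g\,d\nu\,d\nu=\int|T\nu|^2,\qquad
 T\nu:=\frac{\nabla g*\nu}{\sqrt{2\pi}},\qquad \nu=-\frac{\dv T\nu}{\sqrt{2\pi}} .
\end{equation}
For a square, $\|\nu\|_D^2=\iint G_D\,d\nu\,d\nu$. Here $G_D$ is the Neumann Green function with mean zero which solves $-\Delta G_D(\cdot,y)=2\pi(\delta_y-|D|^{-1})$. We can write
\[
 G_D(x,y)=g(x-y)+\frac{\pi(|x|^2+|y|^2)}{2|D|}+h_D(x,y),
\]
where $h_D$ is harmonic in each variable. The middle term does not contribute when $\nu$ has mass zero. For $\bx\in D^k$ and $m$ supported in $\overline D$, we define the Neumann energy
\[
 J_D(\bx,m):=J(\bx,m)+\frac12\iint h_D\,d\nu_0\,d\nu_0,\qquad\text{with }h_{\R^2}:=0 .
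\]

Next we decompose the kernel as $g=g*\delta_0^r+W^r$. The first part is locally bounded. The second part vanishes for $|x|\ge r$, and
\[
 0\le W^r(x)=\log\frac r{|x|}-\frac12\Big(1-\frac{|x|^2}{r^2}\Big)\le\log\frac r{|x|}\qquad\text{for }|x|<r .
\]
Given radii $r_1,\dots,r_k$, the short-range part of the pair interaction is
\begin{equation}\label{W}
 W_{ij}:=g(x_i-x_j)-\iint g\,d\delta_{x_i}^{r_i}d\delta_{x_j}^{r_j}
 =\big(W^{r_i}+W^{r_j}*\delta_0^{r_i}\big)(x_i-x_j)\ge W^{r_i}(x_i-x_j)\ge0 .
\end{equation}
It vanishes if the two discs are disjoint.

\begin{lem}\label{l:J}
The energies $J_D$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item (Restoring the diagonal). Suppose that $B(x_i,r_i)\subset D$ for all $i$, and set
\[
 \nu:=\sum_i\delta_{x_i}^{r_i}-m,\qquad\cE_D(\bx,m):=\frac12\|\nu\|_D^2+\sum_{i<j}W_{ij}\ge0 .
\]
Then
\begin{equation}\label{id}
 J_D(\bx,m)=\cE_D(\bx,m)+\frac12\sum_i\Big(\log r_i-\frac14\Big)-\sum_i(W^{r_i}*m)(x_i).
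\end{equation}
\item (Subadditivity). If $D_j\subset D$ are disjoint squares, then $J_D(\bigcup_j\bx_j,\sum_jm_j)\le\sum_jJ_{D_j}(\bx_j,m_j)$.
\item (Scaling). Dilating $D$, $\bx$ and $m$ by a factor $\tau$, at fixed mass $k$, adds $\frac k2\log\tau$ to $J_D$.
\end{enumerate}
\end{lem}

\begin{proof}
For $D=\R^2$, \eqref{id} follows by expanding $\iint g\,d\nu\,d\nu$ and using $\iint g\,d\delta_0^r\,d\delta_0^r=\frac14-\log r$. For a square we add the term with $h_D$, which by the mean value property is the same for $\nu$ and $\nu_0$. Taking all radii equal to $r\to0$, we obtain
\[
 J_D(\bx,m)=\lim_{r\to0}\Big[\frac12\|\nu\|_D^2+\frac k2\Big(\log r-\frac14\Big)\Big].
\]
Now (ii) follows from $\|\sum\nu_j\|_D^2\le\sum\|\nu_j\|_{D_j}^2$, which is the Cauchy--Schwarz inequality in \eqref{norm}. Property (iii) follows from the dilation invariance of \eqref{norm}.
\end{proof}

\section{Functional setting and preliminaries}\label{s:pre}

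\subsection{A priori bounds}

The first lemma bounds a partition function in terms of a local length scale.

\begin{lem}\label{l:stab}
Let $m$ be a background of mass $k$ and let $v\ge0$ be a weight. Let $R\le R'$ be positive $1$-Lipschitz functions which are constant outside a compact set. Assume that, for some $A>0$,
\begin{gather}
 m(B(x,t))\le At/R(x)\qquad\text{whenever }t\le R(x)/4,\label{s1}\\
 [\log R]^2+[\log R']^2+\int v\,(R')^{-2}\le Ak.\label{s2}
\end{gather}
Let $\cE$ be defined with the radii $r_i=R(x_i)/4$, and let $u:=2\log R'-\frac\beta2\log R$. Then
\[
 \frac1{k!}\int e^{-\beta J(\bx,m)+\frac\beta2\cE(\bx,m)}\prod_iv(x_i)\,d\bx\le\exp\Big(Ck+\int u\,dm\Big),
\]
where $C$ depends only on $A$ and $\beta$.
\end{lem}

\begin{proof}
By \eqref{s1},
\begin{equation}\label{Wm}
 (W^r*m)(x)\le\int_0^rm(B(x,t))\,\frac{dt}t\le\frac{Ar}{R(x)}\qquad\text{for }r\le R(x)/4 .
\end{equation}
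Hence \eqref{id} gives $J\ge\cE+\frac12\sum\log R(x_i)-Ck$. The oscillation of $u$ on each disc $B(x_i,r_i)$ is bounded, and thus
\[
 \sum_iu(x_i)\le\int u\,dm+Ck+[u]\,\|\nu\|\le\int u\,dm+C'k+\frac\beta2\cE .
\]
The integrand is therefore at most $\exp(Ck+\int u\,dm)\prod_iv(x_i)R'(x_i)^{-2}$. We conclude with \eqref{s2} and $k^k\le e^kk!$.
\end{proof}

For the gas in $\Omega$ we use the length scales
\begin{equation}\label{R}
 R_\Lambda(x):=\min\Big\{n^{-1/2},\ \max\{n^{-1},\Lambda^{-2}\dG(x)\}\Big\},\qquad\Lambda\ge1 .
\end{equation}
They are $\Lambda^{-2}$-Lipschitz. They satisfy \eqref{s1} for $m=m_n$, with a constant independent of $\Lambda$ and $n$. Indeed, if $t\le R_\Lambda(x)/4$, then the bulk contributes at most $Cnt^2\le Ct/R_\Lambda(x)$. The wall contributes at most $Cnt$, and only if $\dG(x)\le t$, in which case $R_\Lambda(x)=1/n$. Integrating in tubular coordinates and using $\int_\Omega e^{-\beta\zeta}<\infty$, we also find
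\begin{equation}\label{Rint}
 [\log R_\Lambda]^2\le\frac{Cn}{\Lambda^2},\qquad
 \int_\Omega\frac{e^{-\beta n\zeta}}{R_\Lambda^2}\le C\Lambda^2n,\qquad
 \int\log R_\Lambda\,dm_n=-\frac{1+M}2\,n\log n+o(n).
\end{equation}

The second lemma estimates a sum of small neutral charges.

\begin{lem}\label{l:sum}
Let $\nu_j$ have mass zero and be supported in a disc $B_j$. If no point lies in more than $A$ of these discs, then $\|\sum_j\nu_j\|^2\le2A\sum_j\|\nu_j\|^2$.
\end{lem}

\begin{proof}
Extending $u|_{B_j}$ by inversion in $\partial B_j$ doubles its Dirichlet integral. Hence $\int u\,d\nu_j\le\sqrt2\,\|\nu_j\|\,[u]_{B_j}$. Sum over $j$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Definition of the limit $F$}\label{s:F}

We consider two kinds of cells. In a bulk cell the background is spread over the square. In a wall cell it sits on the midline, and the particles stay above it. For $k\ge1$ and $t\ge0$ set
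\begin{equation}\label{KL}
\begin{aligned}
 K_L^\rb(k)&:=\frac1{k!}\int_{(\square_L)^k}\exp\big(-\beta J_{\square_L}(\bz,k\bar m^\rb)\big)\,d\bz,\\
 K_L^\rw(k,t)&:=\frac1{k!}\int_{(\square_L^+)^k}\exp\Big(-\beta J_{\square_L}(\bz,k\bar m^\rw)-\beta t\sum_{z\in\bz}z_2\Big)\,d\bz .
\end{aligned}
\end{equation}
Both are $1$ for $k=0$. We define
\[
 f_\rb:=\inf_{k\ge1}\frac{-\log K^\rb_{\sqrt k}(k)}k,\qquad f_\rw(t):=\inf_{k\ge1}\frac{-\log K^\rw_k(k,t)}k,
\]
and we name the integrands in \eqref{F}
\begin{equation}\label{phi}
 \varphi_\rb(\rho):=\rho\,(f_\rb+\alpha\log\rho),\qquad
 \varphi_\rw(\sigma,\eta):=\sigma\,\big(f_\rw(\eta/\sigma)+2\alpha\log\sigma\big).
\end{equation}

\begin{lem}\label{l:F}
Both infima are finite and are limits as $k\to\infty$. The function $f_\rw$ is continuous on $[0,\infty)$ and satisfies $|f_\rw(t)|\le C+\log(1+t)$. In particular, $\varphi_\rb$ and $\varphi_\rw$ are continuous on $[0,\infty)$ and $[0,\infty)^2$. Moreover, the quantities
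\[
 -\frac{\log K_L^\rb(k)}{L^2}-\varphi_\rb\Big(\frac k{L^2}\Big)\qquad\text{and}\qquad
 -\frac{\log K_L^\rw(k,\eta)}L-\varphi_\rw\Big(\frac kL,\eta\Big)
\]
are nonnegative. They tend to $0$ as $L\to\infty$, uniformly for bounded $k/L^2$ and for bounded $(k/L,\eta)$, respectively.
\end{lem}

\begin{proof}
Write $b_k:=-\log K^\rb_{\sqrt k}(k)$ and $a_k(t):=-\log K_k^\rw(k,t)$. By Lemma \ref{l:J}(ii) we have $J_{\square_L}\ge J$. We apply Lemma \ref{l:stab} with $v$ the indicator function of the domain of integration. In the bulk cell we take $R=R'=1$. In the wall cell we take $R=R'=\min\{k,\max\{1,d\}\}$, where $d$ is the distance to the midline of $\square_k$. This gives $b_k\ge-Ck$ and $a_k(t)\ge-Ck$.

\emph{The wall cell.} Place squares of sides $k$ and $k'$ next to each other along the midline of $\square_{k+k'}$. Lemma \ref{l:J}(ii) yields $a_{k+k'}\le a_k+a_{k'}$, and thus $a_k/k\to f_\rw$. Restricting a single particle to $|z_1|<\frac14$ and $0<z_2<\frac1{4(1+t)}$ shows that
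\begin{equation}\label{a1}
 f_\rw(t)\le a_k(t)/k\le a_1(t)\le C+\log(1+t).
\end{equation}
Each $a_k$ is continuous, concave and nondecreasing. Hence $f_\rw$ is upper semicontinuous, concave and nondecreasing, and therefore continuous on $[0,\infty)$. By monotonicity, $a_k/k\to f_\rw$ locally uniformly.

\emph{The bulk cell.} Let $k'\ge k$ and $j:=\lfloor\sqrt{k'/k}\rfloor$. Place $j^2$ disjoint squares of area $k$ in $D:=\square_{\sqrt{k'}}$. The remainder $P$ has the integer area $q\le2\sqrt{kk'}$. Let $\bx$ have $k$ points in each small square, and let $\by$ consist of $q$ independent uniform points in $P$. The measure $\sum\delta_{y_i}-1_P$ has expectation zero, so the cross term vanishes in expectation:
\[
 \EE J_D(\bx\cup\by,1_D)=J_D(\bx,1_{D\setminus P})+\EE J_D(\by,1_P).
\]
Let $G^{\rm reg}(x):=\lim_{y\to x}(G_D(x,y)-g(x-y))$. By reflection and scaling, $G^{\rm reg}(x)\le C\log(1+k')+C|\log\dist(x,\partial D)|$. If $q\ge1$, then
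\[
 \EE J_D(\by,1_P)=\frac12\int_PG^{\rm reg}-\frac1{2q}\iint_{P\times P}G_D\le C\sqrt{kk'}\log(1+k'),
\]
because $G_D$ is positive semidefinite. Jensen's inequality in $\by$, the bound $q^q\ge q!$ and Lemma \ref{l:J}(ii) give $b_{k'}\le j^2b_k+C\sqrt{kk'}\log(1+k')$. Thus $\limsup b_{k'}/k'\le b_k/k$ for every $k$, and $b_k/k\to f_\rb$.

\emph{General $L$.} By Lemma \ref{l:J}(iii), for $k\ge1$ the two quantities in the statement equal
\[
 \frac k{L^2}\Big(\frac{b_k}k-f_\rb\Big)\qquad\text{and}\qquad
 \frac kL\Big(\frac{a_k(t)}k-f_\rw(t)\Big)\quad\text{with }t=\frac{\eta L}k .
\]
They are nonnegative. If the prefactor is bounded away from $0$, then $k\to\infty$ and $t$ stays bounded, so they tend to $0$. If the prefactor is small, then they are small, by the boundedness of $b_k/k$ and by \eqref{a1}.
\end{proof}

\subsection{Localization of the square}\label{s:loc}

Fix $\Lambda\ge16$ and a disc $B_*$ which contains $\supp\mu_*$ in its interior. We construct a random family of disjoint cells. From now on $\EE$ denotes the expectation over this family. First we draw $L\in[\Lambda,\Lambda^2]$ with law $dL/(L\log\Lambda)$.

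\emph{Bulk cells.} Take the grid of open squares of side $L/\sqrt n$, uniformly rotated and shifted. The bulk cells are the squares contained in $\{x\in\Omega\cap B_*:\dG(x)\ge2\Lambda^2/\sqrt n\}$. For a bulk cell $Q$, let $\Psi_Q:\square_L\to Q$ be a similarity, and put $\bar m_Q:=\bar m^\rb$.

\emph{Wall cells.} Parametrize each component of $\Gamma$ by arc length on an interval. Take a uniformly shifted grid of mesh $L/n$, and keep the grid intervals contained in the parameter interval. Such an interval, with midpoint $s_Q$, gives the wall cell $Q:=\Psi_Q(\square_L)$, where $\Psi_Q(z):=\Phi(s_Q+z_1/n,\,z_2/n)$. Put $\bar m_Q:=\bar m^\rw$. Note that $n\Psi_Q$ is an isometry up to $o(1)$ in $C^1(\square_L)$, and that $Q\cap\Omega=\Psi_Q(\square_L^+)$.

There are at most $Cn/L^2$ bulk cells and at most $Cn/L$ wall cells. Let $\mathcal U_Q$ be the set of Lipschitz functions on $\square_L$ with $[u]_{\square_L}\le1$ and $\int u\,d\bar m_Q=0$. For a signed measure $\nu$ of any mass, put
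\[
 |\nu|_Q:=\sup_{u\in\mathcal U_Q}\int_Qu\circ\Psi_Q^{-1}\,d\nu .
\]
Up to the change of variables, this is the Neumann norm of $\nu|_Q$ after it has been neutralized by a multiple of $\bar m_Q$. On the unit square we have the Poincar\'e inequality, the trace theorem $H^1\to H^{1/2}$, and the embedding $H^{1/2}\subset L^6$ on segments. By scaling they give, for $u\in\mathcal U_Q$ and any segment $\Sigma\subset\overline{\square_L}$ parallel to a side,
\begin{equation}\label{tr}
 \int_{\square_L}u^2\le CL^2,\qquad\int_\Sigma u^2\le CL,\qquad\int_{\partial\square_L}u^2\,|z_2|^{-1/2}\le CL^{1/2}.
\end{equation}

\begin{lem}\label{l:loc}
Let $\nu$ have mass zero and compact support, and be the sum of a bounded density and a bounded line density on $\Gamma$. If $n$ is large in terms of $\Lambda$, then
\[
 \EE\sum_Q|\nu|_Q^2\le\Big(1+\frac C{\sqrt{\log\Lambda}}\Big)\|\nu\|^2,\qquad
 \EE\sum_Q\nu(Q)^2\le C\|\nu\|^2 .
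\]
\end{lem}

\begin{proof}
Let $\mathcal T:=\{\dG\le\Lambda^2/n\}$. We bound the wall cells by $\int_{\mathcal T}|T\nu|^2$ and the bulk cells by the integral over the complement. The field $T\nu$ is continuous off $\Gamma$ and grows at most logarithmically near $\Gamma$, so we may apply the divergence theorem on every cell.

\emph{Wall cells.} Put $\ell:=L/n$ and $t_Q:=\ell^{1/2}\int_{\partial Q}\dG^{1/2}|T\nu|^2$. We integrate by parts with \eqref{T}, and apply the last bound in \eqref{tr} to the boundary term. This yields
\[
 |\nu|_Q\le(1+o(1))\|T\nu\|_{L^2(Q)}+C\sqrt{t_Q},\qquad \nu(Q)^2\le Ct_Q .
\]
The average of $\sum_Qt_Q$ over the shift is at most
\[
 C\int_{\{\dG\le\ell/2\}}\Big(\frac\dG\ell\Big)^{1/2}|T\nu|^2\,dx+C\ell\int_{\{\dG=\ell/2\}}|T\nu|^2\,ds .
\]
Next we integrate against $d\ell/(\ell\log\Lambda)$. We use $\int_{2d}^\infty(d/\ell)^{1/2}\,d\ell/\ell=\sqrt2$ for the first term and the coarea formula for the second. We obtain
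\[
 \EE\sum_Qt_Q\le\frac C{\log\Lambda}\int_{\mathcal T}|T\nu|^2 .
\]
The cells are disjoint subsets of $\mathcal T$. Hence the triangle inequality gives both claims for the wall cells, with $\int_{\mathcal T}|T\nu|^2$ in place of $\|\nu\|^2$.

\emph{Bulk cells.} Put $\ell:=L/\sqrt n$. We have $\nu(Q)^2\le C\ell\int_{\partial Q}|T\nu|^2$, and averaging over the shift gives the second claim.

For the first claim, take a Lipschitz function $0\le\chi\le1$ which vanishes on $\mathcal T$ and equals $1$ where $\dG\ge2\Lambda^2/\sqrt n$. Let $\nu':=-(2\pi)^{-1/2}\dv(\chi T\nu)$. This is an $L^2$ function with compact support and mass zero. It equals $\nu$ on the bulk cells, and $\|\nu'\|^2\le\int_{\R^2\setminus\mathcal T}|T\nu|^2$. It therefore suffices to estimate the sum of $|\nu'|_Q^2$ over all squares of the grid. Define
\[
 h(\xi):=\sup\Big\{\Big|\int_{\square_1}u(z)e^{-i\xi\cdot z}\,dz\Big|:\ u\text{ complex-valued},\ \int_{\square_1}u=0,\ [u]_{\square_1}\le1\Big\}.
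\]
We expand $|\nu'|_Q^2$ in an orthonormal basis of the functions with mean zero, and apply Plancherel's theorem in the shift variable. In coordinates aligned with the grid, the average of $\sum_Q|\nu'|_Q^2$ over the shift equals
\[
 \int\ell^2h(\ell\xi)^2\,|\widehat{\nu'}(\xi)|^2\frac{d\xi}{(2\pi)^2},\qquad\text{whereas}\qquad
 \|\nu'\|^2=\int\frac{2\pi}{|\xi|^2}\,|\widehat{\nu'}(\xi)|^2\frac{d\xi}{(2\pi)^2}.
\]
Let $\Theta(t)$ be the mean of $|\xi|^2h(\xi)^2/2\pi$ over the circle $|\xi|=t$. After averaging over the rotation, the ratio of the two multipliers is $\Theta(\ell|\xi|)$.

Since $u$ has mean zero, $h(\xi)\le C|\xi|$, and so $\Theta(t)\le Ct^4$. For large $\xi$ we integrate by parts in the direction of $\xi$. The interior term is at most $\|\nabla u\|_{L^2}\le\sqrt{2\pi}$. On each side of the square we use
\[
 \Big|\int_0^1w(s)e^{-i\tau s}\,ds\Big|\le C(1+|\tau|)^{-1/2}\|w\|_{H^{1/2}(0,1)},
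\]
which follows by comparing $w$ with its translate by $\pi/\tau$. This gives
\[
 |\xi|\,h(\xi)\le\sqrt{2\pi}+C(1+|\xi_1|)^{-1/2}+C(1+|\xi_2|)^{-1/2},
\]
and hence $\Theta(t)\le1+Ct^{-1/2}$. Thus $\int_0^\infty(\Theta(t)-1)^+\,dt/t<\infty$. Averaging over $L$, we find $\EE\,\Theta(\ell|\xi|)\le1+C/\log\Lambda$ for every $\xi$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t}}\label{s:pf}

In Section \ref{s:cp} we reduce $K_n$ to configurations of bounded energy per particle. We prove $\liminf F_n\ge F$ in Section \ref{s:inf} and $\limsup F_n\le F$ in Section \ref{s:sup}. Section \ref{s:2} contains the computation of \eqref{beta2}.

\subsection{Compactness}\label{s:cp}

Fix $\theta\in(0,\frac14]$ and $\Lambda\ge\theta^{-2}$, and write $R:=R_\Lambda$. Let $\cE_\theta$ and $\nu_\theta$ be the quantities in Lemma \ref{l:J}(i) for $D=\R^2$, $m=m_n$ and $r_i=\theta R(x_i)$.

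We apply Lemma \ref{l:stab} with $R'=R_1$ and $v=1_\Omega e^{-\beta n\zeta}$. By \eqref{Rint}, the configurations with $\cE_{1/4}>An$ contribute at most
\[
 \exp\big(-\alpha(1+M)n\log n+(C-\beta A/2)n\big)
\]
to $K_n$. We fix $A$, independently of $\theta$ and $\Lambda$, such that $C-\beta A/2\le-F$. For the liminf inequality it then suffices to bound the contribution of
\[
 \mathcal G:=\{\bx\in\Omega^n:\cE_{1/4}\le An\}.
\]

Let $\bx\in\mathcal G$ and $N_i:=\#\{j:|x_j-x_i|\le4R(x_i)\}$. We claim that
\begin{equation}\label{cp}
 \cE_\theta\le Cn|\log\theta|,\qquad\sum_iN_i\le Cn,\qquad
 \Big|\sum_i\log R(x_i)+\frac{1+M}2\,n\log n\Big|\le\frac{Cn}\Lambda+o(n).
\end{equation}
The first bound follows by writing \eqref{id} for $\theta$ and for $\frac14$, and using \eqref{Wm}.

For the second, cover the plane by discs $B(y_l,R(y_l)/50)$ such that the discs $B(y_l,5R(y_l))$ have bounded overlap. This is possible because $R$ varies slowly. Let $n_l$ be the number of particles in the $l$-th small disc. By \eqref{W}, any two of them contribute at least $\log2-\frac38>0$ to $\cE_{1/4}$. Hence $\sum_iN_i\le C\sum_ln_l^2\le C'(n+\cE_{1/4})$.

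For the third, note that $\log R$ oscillates by at most $C\Lambda^{-2}$ on each disc $B(x_i,R(x_i)/4)$. Moreover, $|\int\log R\,d\nu_{1/4}|\le[\log R]\,\|\nu_{1/4}\|$. Now use \eqref{Rint}.

\subsection{Liminf inequality}\label{s:inf}

We keep $\theta$ and $\Lambda$, take $r_i=\theta R(x_i)$ and $\nu=\nu_\theta$, and use the random cells of Section \ref{s:loc}. In Steps 1--3 we fix $\bx\in\mathcal G$. We write $\e$ for any quantity which depends only on $n,\Lambda,\theta$, and which tends to $0$ when we let first $n\to\infty$, then $\Lambda\to\infty$ and then $\theta\to0$.

\emph{Step 1: particles near the boundary of a cell.}
We say that a cell $Q$ \emph{keeps} particle $i$ if $x_i\in Q$ and $\dist(\Psi_Q^{-1}(x_i),\partial\square_L)>2\theta$. It \emph{cuts} particle $i$ if it does not keep it, although $B(x_i,r_i)$ meets $Q$. A particle that no cell keeps is \emph{lost}. Let $k_Q$ be the number of particles kept by $Q$, let $\bz_Q\in(\square_L)^{k_Q}$ be their preimages under $\Psi_Q$, and let $n_0$ be the number of lost particles.

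For a particle which $Q$ keeps or cuts, $R(x_i)$ equals $n^{-1/2}$ if $Q$ is a bulk cell, and $n^{-1}$ if $Q$ is a wall cell. In the variable $z$, the discs thus have radius $\theta$, up to a distortion $o(1)$. Let $\lambda_Q$ be the sum of $\delta_{x_i}^{r_i}|_Q$ over the particles cut by $Q$. Then
\begin{equation}\label{kept}
 \sum_{i\text{ kept by }Q}\delta_{x_i}^{r_i}=(\nu+m_n)|_Q-\lambda_Q .
\end{equation}

Put $c_Q:=L\sum_{i\text{ cut by }Q}N_i$. We claim that
\begin{equation}\label{cut}
 |\lambda_Q|_Q^2+\lambda_Q(Q)^2\le Cc_Q,\qquad\EE\sum_Qc_Q\le C\theta n .
\end{equation}
In the variable $z$, the measure $\lambda_Q$ lives in the strip of width $1$ along $\partial\square_L$. Cover this strip by at most $CL$ unit squares $q$ which lie in it and have bounded overlap. Let $n_q$ be the number of cut particles whose disc meets $q$. Then $\sum_qn_q^2\le Cc_Q/L$, which gives the bound on $\lambda_Q(Q)$. On $q$ the measure has mass at most $n_q$ and $L^2$ norm at most $Cn_q/\theta$. For $u\in\mathcal U_Q$, the Poincar\'e inequality on $q$ and the second bound in \eqref{tr} give
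\[
 \Big|\int u\circ\Psi_Q^{-1}\,d\lambda_Q\Big|
 \le C\sum_qn_q\big(\|u\|_{L^2(q)}+\theta^{-1}\|\nabla u\|_{L^2(q)}\big)
 \le C'\sqrt{c_Q/L}\,\big(\sqrt L+\theta^{-1}\big).
\]
Since $L\ge\theta^{-2}$, this proves the first part of \eqref{cut}.

A cut particle lies within $3\theta R(x_i)$ of a side of a cell, and it is cut by at most four cells. Given $L$, the probability of being this close to a side of a bulk cell, or to a side of a wall cell that crosses $\Gamma$, is at most $C\theta/L$. The particle is this close to one of the other two sides of a wall cell only if $|L-2n\dG(x_i)|\le C\theta$. The expectation of $L$ times the indicator of this event is at most $C\theta/\log\Lambda$. Together with $\sum N_i\le Cn$, this proves the second part of \eqref{cut}.

\emph{Step 2: the number of particles in a cell.}
By \eqref{kept}, $k_Q-m_n(Q)=\nu(Q)-\lambda_Q(Q)$. Hence Lemma \ref{l:loc}, \eqref{cp} and \eqref{cut} give
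\begin{equation}\label{num}
 \EE\sum_Q\big(k_Q-m_n(Q)\big)^2\le Cn|\log\theta| .
\end{equation}
There are at most $Cn/\Lambda$ cells, and $\sum_Qm_n(Q)=n-o(n)$. Therefore
\begin{equation}\label{lost}
 \EE\,n_0\le Cn\sqrt{|\log\theta|/\Lambda}+o(n).
\end{equation}

For a bulk cell put $K_Q(k):=K_L^\rb(k)$ and $\eta_Q:=0$. For a wall cell put $\eta_Q:=\eta(s_Q)$ and $K_Q(k):=K_L^\rw(k,\eta_Q)$. By Lemma \ref{l:F},
\begin{equation}\label{sumK}
 -\sum_Q\log K_Q(k_Q)\ge\sum_{\rm bulk}L^2\varphi_\rb\Big(\frac{k_Q}{L^2}\Big)+\sum_{\rm wall}L\,\varphi_\rw\Big(\frac{k_Q}L,\eta_Q\Big).
\end{equation}
If we replace $k_Q$ by $m_n(Q)$, then the right-hand side becomes $nF+o(n)$. Indeed, the cell averages of $\rho$ are bounded and converge to $\rho$ in $L^2$, uniformly in the grid, while $\sigma$ and $\eta$ are continuous.

To estimate the error of this replacement, note that both functions $\varphi$ are continuous and grow subquadratically. For every $\delta>0$ we thus have $|\varphi(t)-\varphi(t')|\le\delta+C_\delta(t-t')^2$ for all $t\ge0$, provided that $t'$ and $\eta$ are bounded. By \eqref{num}, the expected error is at most $C\delta n+C_\delta'n|\log\theta|/\Lambda$. Hence
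\begin{equation}\label{step2}
 -\EE\sum_Q\log K_Q(k_Q)\ge nF-\e n .
\end{equation}

\emph{Step 3: the energy of a cell.}
Let $J_Q:=J_{\square_L}(\bz_Q,k_Q\bar m_Q)$ and
\[
 e_Q:=\Big\|\sum_{z\in\bz_Q}\delta_z^\theta-k_Q\bar m_Q\Big\|_{\square_L}
 =\sup_{u\in\mathcal U_Q}\sum_{z\in\bz_Q}\int u\,d\delta_z^\theta .
\]
For a kept particle, the pull-back of $\delta_{x_i}^{r_i}$ under $\Psi_Q$ differs from $\delta_z^\theta$ by $o(1)$ in $L^2$. Hence \eqref{tr}, \eqref{kept} and \eqref{cut} imply
\[
 e_Q\le|\nu|_Q+|m_n|_Q+C\sqrt{c_Q}+o(1)k_Q .
\]
Dividing the cells into unit squares shows that $\sum_Qk_Q^2\le CL^2\sum_iN_i\le C'\Lambda^4n$.

Next, $\sum_Q|m_n|_Q^2=o(n)$. In a bulk cell we may subtract from $\rho$ its average $\bar\rho_Q$, which gives $|m_n|_Q^2\le CL^2n\int_Q|\rho-\bar\rho_Q|^2$. In a wall cell we may subtract $\sigma(s_Q)$ from $\sigma$, and the pull-back of $n\rho\,dx$ has density $O(1/n)$. Thus $|m_n|_Q=o(1)$ there.

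With the triangle inequality, Lemma \ref{l:loc}, \eqref{cp} and \eqref{cut}, we obtain
\[
 \EE\sum_Qe_Q^2\le\|\nu\|^2+Cn\Big(\frac{|\log\theta|}{\sqrt{\log\Lambda}}+\sqrt{\theta|\log\theta|}\Big)+o(n)=\|\nu\|^2+\e n .
\]

We now apply \eqref{id} in $\square_L$ with radius $\theta$, and drop its last term. The short-range terms depend only on the ratio of distance and radius, and $\Psi_Q$ distorts this ratio by a factor $1+o(1)$. They therefore differ from the corresponding $W_{ij}$ by $o(1)$, and
\[
 J_Q\le\frac12e_Q^2+\sum_{i<j\text{ kept by }Q}W_{ij}+\frac{k_Q}2\Big(\log\theta-\frac14\Big)+o(1)k_Q^2 .
\]
We sum over $Q$ and use $W_{ij}\ge0$ and \eqref{lost}. Then we apply \eqref{id} in the plane, together with \eqref{Wm}. This gives
\begin{equation}\label{step3}
 \EE\sum_QJ_Q\le\cE_\theta+\frac n2\Big(\log\theta-\frac14\Big)+\e n
 \le J(\bx,m_n)-\frac12\sum_i\log R(x_i)+\e'n ,
\end{equation}
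where $\e'$ is a quantity of the same type as $\e$.

\emph{Step 4: integration.}
Since $\zeta$ is nonnegative and $C^1$, every kept particle $x_i=\Psi_Q(z)$ satisfies $n\zeta(x_i)\ge\eta_Qz_2-o(1)$. For each family of cells, define on $\Omega^n$ the function
\[
 \mathcal H(\bx):=\sum_Q\Big(\beta J_Q+\beta\eta_Q\sum_{z\in\bz_Q}z_2+\log K_Q(k_Q)+\frac{k_Q}\Lambda\Big)
 +\sum_{i\text{ lost}}\big(\beta n\zeta(x_i)+3\log\Lambda\big).
\]
We combine \eqref{cp}, \eqref{lost}, \eqref{step2} and \eqref{step3}, and recall that $2\alpha=2-\beta/2$. For all $\bx\in\mathcal G$ this yields
\[
 \beta J(\bx,m_n)+\beta n\sum_i\zeta(x_i)-2\sum_i\log R(x_i)\ge\EE\,\mathcal H(\bx)+\alpha(1+M)n\log n+nF-\e n .
\]
By Jensen's inequality, the contribution of $\mathcal G$ to $K_n$ is at most
\[
 e^{-\alpha(1+M)n\log n-nF+\e n}\ \EE\bigg[\frac1{n!}\int_{\Omega^n}e^{-\mathcal H(\bx)}\prod_i\frac{dx_i}{R(x_i)^2}\bigg].
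\]
Fix a family of cells. Whether a particle is kept, and by which cell, depends only on its own position. If we drop the constraint that the total number of particles is $n$, then the integral factorizes. In a cell we have $R^{-2}dx=(1+o(1))\,dz$. By \eqref{KL}, each cell thus contributes at most
\[
 \sum_{k\ge0}\big((1+o(1))e^{-1/\Lambda}\big)^k\le C\Lambda .
\]
By \eqref{Rint}, the lost particles contribute at most $\exp(\Lambda^{-3}\int_\Omega e^{-\beta n\zeta}R^{-2})\le e^{Cn/\Lambda}$. There are at most $Cn/\Lambda$ cells, so the bracket is bounded by $e^{\e n}$. Together with Section \ref{s:cp}, this proves $\liminf F_n\ge F$.

\subsection{Limsup inequality}\label{s:sup}

Fix a large $L$ and put $\ell:=L/\sqrt n$. We approximate $m_n$ by a background which is uniform on each of many squares or segments, and has integer mass there. The cells in this section are deterministic, and all of them are exact squares.

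\emph{Step 1: the cells.}
First we move the bulk mass away from the wall. Let $\rho_n$ be the image of $\rho$ under the map which sends $\Phi(s,y)$ to $\Phi(s,y+3\ell)$ for $0\le y<3\ell$, and which is the identity elsewhere. Then $\rho_n\le C$, and $\rho_n\to\rho$ in $L^2$. Moreover,
\[
 \Big|\int u\,(\rho_n-\rho)\Big|\le C\ell\int_{\{\dG<6\ell\}}|\nabla u|\le C'\ell^{3/2}[u],
\]
so that $\|n(\rho_n-\rho)\|^2\le Cn^2\ell^3=o(n)$.

The bulk cells are the squares of a grid of side $\ell$ which tile a bounded rectangle containing a fixed neighbourhood of $\supp\mu_*$. We give a bulk cell the mass $p_Q:=n\int_Q\rho_n$. If $p_Q>0$, then $Q$ lies in $\Omega$ at distance at least $\ell$ from $\Gamma$.

Next we divide each component of $\Gamma$ into arcs of equal length, between $L/n+n^{-3/2}$ and $L/n+2n^{-3/2}$. To an arc $I$ with midpoint $s_Q$ we assign the square $Q$ of side $L/n$ which is centred at $\Phi(s_Q,n^{-3/2})$ and aligned with the tangent at $s_Q$. We give it the mass $p_Q:=n\int_I\sigma$. On this scale $\Phi$ is affine up to $O(n^{-2})$. Hence these wall cells are disjoint, and their upper halves lie in $\Omega$.

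In this section $\bar m_Q$ denotes the uniform probability measure on $Q$ for a bulk cell, and on the midline of $Q$ for a wall cell. We have $\sum_Qp_Q=n$ and
\begin{equation}\label{app}
 \Big\|m_n-\sum_Qp_Q\bar m_Q\Big\|^2=o(n).
\end{equation}
Indeed, by the Poincar\'e inequality, replacing $n\rho_n$ by its cell averages changes it by $n\ell\,o(1)$ in norm. At the wall, the measure $n\sigma\,ds|_I-p_Q\bar m_Q$ has mass zero. After blowing up by the factor $n$, the arc converges in $C^1$ to the midline, and both line densities are $\sigma(s_Q)+o(1)$. The logarithmic energy of this measure is therefore $o(1)$. Lemma \ref{l:sum} now gives \eqref{app}.

\emph{Step 2: integer masses.}
We number the bulk cells row by row, in alternating directions, and then the wall cells along each component of $\Gamma$. With boundedly many exceptions, consecutive cells are neighbours of the same kind. Let $P_j:=p_1+\dots+p_j$ and $k_j:=\lfloor P_j\rfloor-\lfloor P_{j-1}\rfloor$. Then $\sum k_j=n$ and $|k_j-p_j|<1$, and $k_j=0$ whenever $p_j=0$. The wall cells receive $Mn+O(1)$ particles. Summation by parts gives
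\[
 \sum_j(p_j-k_j)\bar m_j=\sum_j\big(P_j-\lfloor P_j\rfloor\big)(\bar m_j-\bar m_{j+1}).
\]
Here $\|\bar m_j-\bar m_{j+1}\|^2$ is at most $C$ for neighbours, and at most $C\log n$ for the exceptions. There are at most $Cn/L$ cells. By Lemma \ref{l:sum} and \eqref{app}, the background $m':=\sum_Qk_Q\bar m_Q$ satisfies
\begin{equation}\label{mprime}
 \|m_n-m'\|^2\le Cn/L .
\end{equation}

\emph{Step 3: the energy.}
Let $\bx$ have $k_Q$ points in each bulk cell and in the upper half of each wall cell. The occupied cells are disjoint. Put $R_i:=n^{-1/2}$ for the particles in bulk cells and $R_i:=n^{-1}$ for the others. We map each cell onto $\square_L$ by a similarity, and define $\bz_Q$, $J_Q$, $\eta_Q$ and $K_Q$ as in Section \ref{s:inf}. By Lemma \ref{l:J}(ii),(iii),
\[
 J(\bx,m')\le\sum_QJ_Q+\frac12\sum_i\log R_i .
\]
Take the radii $r_i:=R_i/L$. The density of $m'$ in the bulk cells and its line density in the wall cells are at most $Cn$. Hence $(W^{r_i}*m')(x_i)\le C/L$. With $\delta:=L^{-1/2}$, Young's inequality gives
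\[
 \cE(\bx,m_n)\le(1+\delta)\,\cE(\bx,m')+\delta^{-1}\|m_n-m'\|^2 .
\]
We apply \eqref{id} for both backgrounds and use \eqref{mprime}. This yields
\begin{equation}\label{up}
 J(\bx,m_n)\le\frac12\sum_i\log R_i+(1+\delta)\sum_QJ_Q+Cn\delta\log L .
\end{equation}

Next we show that
\begin{equation}\label{upz}
 n\sum_i\zeta(x_i)\le\sum_Q\eta_Q\sum_{z\in\bz_Q}z_2+o(n).
\end{equation}
The arc of an occupied wall cell contains a point of $\supp\sigma$. At this point $\zeta$ and its tangential derivative vanish. Hence $n\zeta\le\eta_Qz_2+o(1)$ in the upper half of the cell.

A bulk cell contains at most $CL^2$ particles. At most $C/\ell$ occupied bulk cells come within $20\ell$ of $\Gamma$. They lie within $5\ell$ of $S$, so $\zeta=o(\ell)$ on them by \eqref{z1}. They contribute $o(n)$ to \eqref{upz}. Every other occupied bulk cell meets $S$. On such a cell, \eqref{z2} gives $\zeta\le C\dist(\cdot,S)^2\le C'|Q\setminus S|$. These cells contribute at most
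\[
 CL^2n\,\big|\{0<\dist(\cdot,S)\le2\ell\}\big|=o(n).
\]
This proves \eqref{upz}.

\emph{Step 4: integration.}
We restrict the integral in \eqref{Fn} to the configurations of Step 3, and use \eqref{up} and \eqref{upz}. With $\mathcal H_Q:=\beta J_Q+\beta\eta_Q\sum_{z\in\bz_Q}z_2$ we obtain
\[
 K_n\ge e^{-Cn\delta\log L-o(n)}\prod_iR_i^{2\alpha}\ \prod_Q\frac1{k_Q!}\int e^{-(1+\delta)\mathcal H_Q}\,d\bz .
\]
The first product equals $\exp(-\alpha(1+M)n\log n+O(\log n))$. By H\"older's inequality, the factor of the cell $Q$ is at least $K_Q(k_Q)^{1+\delta}L^{-2\delta k_Q}$. Hence
\[
 F_n\le-\frac{1+\delta}n\sum_Q\log K_Q(k_Q)+C\delta\log L+o(1).
\]
By Lemma \ref{l:F}, inequality \eqref{sumK} holds with equality for the present cells, up to an error $n\e_L$, where $\e_L\to0$ as $L\to\infty$. Since $|k_Q-p_Q|<1$ and the functions $\varphi$ are locally uniformly continuous, we may replace $k_Q$ by $p_Q$ at the cost of a similar error. The resulting sum is $nF+o(n)$, as in Section \ref{s:inf}. Letting $n\to\infty$ and then $L\to\infty$, we conclude that $\limsup F_n\le F$.

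\subsection{The case $\beta=2$}\label{s:2}

It remains to prove \eqref{beta2}. We apply the expansion just proved to two examples. If $\beta=2$ and $\Omega$ and $V$ are rotation invariant, then the monomials are orthogonal. Expanding the Vandermonde determinant gives
\[
 Z_n=\prod_{j=1}^n\int_\Omega|x|^{2j-2}e^{-2nV(x)}\,dx .
\]

First take $\Omega=\R^2$ and $V(x)=|x|^2/2$. Then $\rho=1/\pi$ on the unit disc, and $F=f_\rb-\frac12\log\pi$. By Stirling's formula,
\[
 \log Z_n=\sum_{j=1}^n\log\frac{\pi(j-1)!}{n^j}=-\frac34n^2-\frac12n\log n+\frac n2\log(2\pi^3)+o(n).
\]
Hence $f_\rb=-\frac12\log(2\pi^2)$.

Next take $\Omega=\{\frac12\le|x|\le1\}$ and $V(x)=-c\log|x|$ with $c\ge0$. By \eqref{EL}, $\mu_*$ is uniform on the unit circle, with $E(\mu_*)=0$ and $\zeta=V$. On this circle $\sigma=1/2\pi$ and $\eta=c$. Thus $M=1$ and $F=f_\rw(2\pi c)-\log2\pi$. On the other hand,
\[
 \log Z_n=\sum_{j=1}^n\log\frac{\pi(1-4^{-j-nc})}{j+nc}=-n\log n-n\int_0^1\log\frac{x+c}\pi\,dx+o(n).
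\]
Hence $f_\rw(2\pi c)=\int_0^1\log(2x+2c)\,dx$. This proves \eqref{beta2} and completes the proof of Theorem \ref{t}. \qed

\end{document}
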